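\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RapDec}{\mathrm{RapDec}}

\begin{document}

\title[An elementary proof of a pinned distance theorem]{An elementary proof of the Du--Ou--Ren--Zhang bound for the Falconer distance problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Du, Ou, Ren and Zhang proved that a compact set $E\subset\R^d$, $d\ge3$, of Hausdorff dimension above $\frac d2+\frac14-\frac1{8d+4}$ has a pinned distance set of positive Lebesgue measure. We give a short, self-contained proof that uses no decoupling and no sum-product or Furstenberg-type estimate. The same proof lowers the pinned threshold slightly in every dimension $d\ge3$.
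\end{abstract}

\maketitle

\section{Introduction}

In 1985 Falconer \cite{Fal} asked which lower bound on the dimension of a set forces its distances to occupy positive length. For a compact set $E\subset\R^d$ and a point $x$, write
\[
\Delta(E):=\{|x-y|:x,y\in E\},\qquad \Delta_x(E):=\{|x-y|:y\in E\}.
\]
Falconer showed that $\dim_H(E)>\frac{d+1}2$ implies $|\Delta(E)|>0$. The conjecture named after him says that $\frac d2$ is the right threshold. This paper gives an elementary proof of the following theorem.

\begin{theorem}[Du--Ou--Ren--Zhang \cite{DORZ}]\label{thm:main}
If $d\ge3$ and $E\subset\R^d$ is compact with $\dim_H(E)>\frac d2+\frac14-\frac1{8d+4}$, then $|\Delta(E)|>0$.
\end{theorem}

Earlier thresholds include $\frac43$ in the plane (Wolff \cite{Wolff}), $\frac d2+\frac13$ (Erdo\u{g}an \cite{Erd}), and
\[
\begin{cases}
\frac54, & d=2\quad\text{(Guth--Iosevich--Ou--Wang \cite{GIOW})},\\
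\frac d2+\frac14+\frac1{8d-4}, & d\ge3\quad\text{(Du--Zhang \cite{DZ})},\\
\frac d2+\frac14, & d\ge4\text{ even}\quad\text{(Du--Iosevich--Ou--Wang--Zhang \cite{DIOWZ})}.
\end{cases}
\]
We prove Theorem \ref{thm:main} in the stronger, pinned form obtained in \cite{DORZ}.

\begin{theorem}[Du--Ou--Ren--Zhang \cite{DORZ}]\label{thm:pinned}
Under the hypotheses of Theorem \ref{thm:main}, $|\Delta_x(E)|>0$ for some $x\in E$.
\end{theorem}

A proof of the full conjecture was recently released by OpenAI \cite{OAI}. It has been simplified by Inami, Li, Liang, Liu and Romero Acosta \cite{ILLLR} and reworked by Burstein, Iosevich and Yavicoli \cite{BIY}. That result contains Theorem \ref{thm:main}, but it concerns $\Delta(E)$ and does not imply Theorem \ref{thm:pinned}. To our knowledge, Theorem \ref{thm:pinned} has remained the best pinned result for $d\ge3$. Changing one parameter in our proof improves it.

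\begin{theorem}\label{thm:better}
Let $d\ge3$ and
\[
e_d:=\frac{2d}{5d+3+\sqrt{17d^2-10d+9}}<\frac14-\frac1{8d+4}.
\]
If $E\subset\R^d$ is compact and $\dim_H(E)>\frac d2+e_d$, then $|\Delta_x(E)|>0$ for some $x\in E$.
\end{theorem}

Here $e_3=0.203\ldots$, and $e_d\to0.219\ldots$ as $d\to\infty$. We do not treat the bounds in \cite{DORZ} for $\dim_H(\Delta_x(E))$ below the threshold.

\subsection*{Old and new ideas}

The proof in \cite{DORZ}, like its variant \cite{DORZ2}, rests on two deep theorems. One is the refined decoupling inequality of \cite{GIOW}, which depends on the theorem of Bourgain and Demeter \cite{BD}. The other is Ren's sharp radial projection theorem \cite{Ren}, which depends on a Furstenberg-type estimate and on discretized sum-product theory. The proofs of the full conjecture also need an input of the second kind: Ren's theorem in \cite{ILLLR}, and a planar incidence theorem for odd $d$ in \cite{OAI,BIY}. We use neither kind. Apart from textbook facts, everything we need is proved below.

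As in \cite{GIOW}, we discard bad directions in $L^1$. As in \cite{LiuL2}, we control the rest by a weighted $L^2$ estimate for the sphere. We prove that estimate by passing from small cubes to larger ones. One step costs the number of small cubes in a tube that points at another point of $E$. This is the $L^2$ ball inflation of Liu \cite{LiuReg} and Gan--Liu--Wu \cite{GLW}. The latter paper reproves the planar threshold $\frac54$ without decoupling, and is the closest earlier work. Angular cutoffs attached to cubes, like ours, appear in \cite{OAI,ILLLR}. The encoding of cube masses by a Lipschitz function comes from Keleti--Shmerkin \cite{KS}.

Two points appear to be new. The first is that a sharp bound for tubes can be replaced by a non-sharp bound for $2$-planes. Two tubes through one point, each containing $N$ cubes, produce $N^2$ pairs of cubes in a plane, so light planes force fairly light tubes. We only need that a typical plane spanned by three points of $E$ carries mass at most about $\delta^{(d-1)/2}$ at scale $\delta$. This follows from a rounding argument. The exponents for $j$-planes form a concave sequence in $j$, by the same count of pairs, and this sequence cannot jump over an integer, by a Marstrand-type estimate.

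The second point is that the resulting loss in ball inflation is affordable, once inflation is combined with the decay of the Fourier transform of the sphere. This is Lemma \ref{lem:onevar}, a statement about functions of one variable.

\subsection*{Outline of the paper}

Section \ref{sec:main} reduces Theorem \ref{thm:pinned} to two propositions. Section \ref{sec:radial} contains the geometry of planes and tubes. The two propositions are proved in Sections \ref{sec:cutoff} and \ref{sec:distance}, and Theorem \ref{thm:better} in Section \ref{sec:better}.

\subsection*{Notations}

We put
\[
\kappa:=\tfrac{d-1}2,\qquad k:=\lfloor d/2\rfloor+1 .
\]
The parameter $R$ runs over large powers of $2$. Constants in $\lesssim$ and $\sim$ may depend on the measure and on fixed parameters such as $\eps$, but not on $R$. A quantity is $\RapDec(R)$ if it is $\lesssim_N R^{-N}$ for all $N$. It is \emph{negligible} if it is $\lesssim R^{-c}$ for some $c>0$, where $c$ may depend on the fixed parameters. A set is negligible if its measure is.

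For $0\le t\le1$, $\cD_t$ is the family of dyadic cubes of side $2^{-\lfloor t\log_2R\rfloor}\sim R^{-t}$, and $Q_t(x)$ is the one containing $x$. We write $V^{(\delta)}$ for the open $\delta$-neighborhood of $V$, $\ell_{xy}$ for the line through $x$ and $y$, and $K|_x:=\{y:(x,y)\in K\}$. The total mass of a measure $\nu$ is $|\nu|$, and $\pi\nu$ is its image under a map $\pi$. An \emph{$\alpha$-dimensional measure} is a probability measure with $\mu(B(x,\delta))\lesssim\delta^\alpha$ for all balls.

Besides Frostman's lemma, we use two standard facts; see \cite{Mat}. If $\nu$ is a measure on $\R^D$ with $|\nu|\le1$, then
\begin{equation}\label{eq:energy}
\int_{|\xi|\le N}|\widehat\nu(\xi)|^2\,d\xi\lesssim N^D\sup_z\nu(B(z,1/N)).
\end{equation}
For $|\xi|\ge1$ and a constant $c_d\ne0$,
\begin{equation}\label{eq:sphere}
\int_{S^{d-1}}e^{i\xi\cdot\omega}\,d\omega=|\xi|^{-\kappa}\big(c_de^{i|\xi|}+\overline{c_d}\,e^{-i|\xi|}\big)+O(|\xi|^{-\kappa-1}).
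\end{equation}

\section{Main estimates}\label{sec:main}

Let $d\ge3$ and $\frac d2<\alpha<\dim_H(E)$. After rescaling, $E\subset[0,\frac1{2d}]^d$. Fix an $\alpha$-dimensional measure $\mu$ on $E$. We first select the pairs of points whose distances will be used.

\begin{lemma}\label{lem:plates}
Suppose that $\mu$ vanishes on every $k$-plane. Then there are $\eta>0$ and a symmetric compact set $K\subset E\times E$, disjoint from the diagonal and with $\mu\times\mu(K)>0$, such that the following holds. If $H$ is a $k$-plane and $H^{(\delta)}$ contains both points of some pair in $K$, then $\mu(H^{(\delta)})\lesssim\delta^\eta$.
\end{lemma}

Given $\beta\in(0,1)$, let $K_R$ be the union of the products $P\times P'$, with $P,P'\in\cD_\beta$, that meet $K$. These sets decrease to $K$ as $R\to\infty$, and $|x-y|\sim1$ on $K_R$.

\begin{definition}\label{def:cutoff}
Let $0\le a\le1$ and let $X=X_R\subset E$ be Borel. A \emph{cutoff of level $a$ on $X$} is a family of Borel functions $\chi=\chi_R:X\times S^{d-1}\to[0,1]$ such that:
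\begin{enumerate}[(i)]
\item $|\nabla_\omega^m\chi|\lesssim_mR^{m(1-a)/2}$ for all $m$;
\item for some $\eps>0$, every $(x,y)\in K_R\cap(X\times E)$ outside a $\mu\times\mu$-negligible set satisfies
\[
\chi(x,\omega)=1\quad\text{whenever }|(x-y)\wedge\omega|\le R^{\eps-1/2}.
\]
\end{enumerate}
\end{definition}

For $R\le r\le4R$, define $U_\chi:L^2(\mu)\to L^2(S^{d-1})$ by
\[
U_\chi g(\omega):=\int_Xe^{-irx\cdot\omega}\chi(x,\omega)g(x)\,d\mu(x).
\]
All bounds for $U_\chi$ are understood to be uniform in $r$.

\begin{prop}\label{prop:L2}
Let $\mu$ and $K$ be as in Lemma \ref{lem:plates}, let $p\ge d+1$, and let
\begin{equation}\label{eq:taup}
\tau<\tau_p:=\min\Big\{\Big(1-\frac1p\Big)\alpha,\ \kappa+\frac{\kappa}{2p-4-\kappa}\Big\}.
\end{equation}
For every $\beta\in(0,1)$ there is a cutoff $\chi$ of level $0$ on $E$ with $\|U_\chi\|^2\lesssim R^{-\tau}$.
\end{prop}

\begin{prop}\label{prop:distance}
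Let $d\ge2$, and let $\mu$ be any $\alpha$-dimensional measure on a compact set $E\subset\R^d$ of diameter at most $1$. Let $K\subset E\times E$ be compact and disjoint from the diagonal, with $\mu\times\mu(K)>0$. Suppose that a cutoff $\chi$ of level $0$ on $E$ satisfies $\|U_\chi\|^2\lesssim R^{-\tau}$ with $\tau>d-\alpha+2d\beta$. Then $|\Delta_x(E)|>0$ for some $x\in E$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:pinned} using Propositions \ref{prop:L2} and \ref{prop:distance}]
The threshold equals $\frac{d(d+1)}{2d+1}$, and we take $\alpha$ above it.

Suppose first that $\mu(H)>0$ for some $k$-plane $H$. Since $2\le k\le d-1$, we have $\alpha>\frac{k+1}2$, and we are in the range of Peres and Schlag \cite{PS}. To argue directly, work in $H\cong\R^k$ with the normalized measure $\mu|_H$ and with $\chi\equiv1$. By \eqref{eq:sphere}, the kernel of $U_\chi^*U_\chi$ is $O((R|x-x'|)^{-(k-1)/2})$, so Schur's test gives $\|U_\chi\|^2\lesssim R^{-(k-1)/2}$. As $\frac{k-1}2>k-\alpha$, Proposition \ref{prop:distance} applies in $\R^k$, with $\beta$ small and $K$ the set of pairs at distance at least a small constant.

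Otherwise, take $K$ from Lemma \ref{lem:plates} and $p=d+1$. Then
\[
\tau_p=\min\Big\{\frac{d\alpha}{d+1},\ \kappa+\frac13\Big\}>\kappa+\frac{d+1}{4d+2}=\frac{d^2}{2d+1}>d-\alpha .
\]
Choose $\tau\in(d-\alpha,\tau_p)$, then choose $\beta$ small, and apply the two propositions.
\end{proof}

\section{Heavy plates and radial projections}\label{sec:radial}

\subsection{Removing heavy plates}

The following argument adapts one of Orponen \cite{Orp} and Shmerkin \cite[Appendix B]{Shm}, which is also used in \cite{DORZ}.

\begin{proof}[Proof of Lemma \ref{lem:plates}]
Let $t_0=\frac1{100}$. By compactness, if $\delta_0$ is small then $\mu(H^{(\delta_0)})\le t_0$ for all $k$-planes $H$. Put $\delta_i=\delta_{i-1}^{3/2}$ and $t_i=t_{i-1}^{3/2}$. Call a plate $H^{(\delta_i)}$ \emph{heavy} if its mass exceeds $t_i$. Let $Z_i\subset E\times E$ be the relatively open set of pairs lying in a common heavy plate of width $\delta_i$. Thus $Z_0=\emptyset$.

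Fix $i\ge1$. Choose heavy plates $H_1^{(\delta_i)},H_2^{(\delta_i)},\dots$ for as long as possible, subject to
\[
E\cap H_m^{(\delta_i)}\not\subset H_l^{(\delta_{i-1})}\qquad(l<m).
\]
For $l<m$, some affine function with unit gradient vanishes on $H_l$ and exceeds $\delta_{i-1}/2$ at a point of $H_m\cap B(0,2)$. If $E\cap H_l^{(\delta_i)}\cap H_m^{(\delta_i)}$ is nonempty, this function has gradient $\gtrsim\delta_{i-1}$ along $H_m$. The intersection therefore lies within $O(\delta_i/\delta_{i-1})=O(\delta_i^{1/3})$ of a $(k-1)$-plane, and its mass is $\lesssim\delta_i^{(\alpha-k+1)/3}$. Since $\alpha>k-1$, this is at most $t_i^2/10$ for all $i$ if $\delta_0$ is small.

A union of $\lceil2/t_i\rceil\le3/t_i$ chosen plates would thus have mass at least $2-\frac9{20}>1$. So at most $2/t_i$ plates are chosen. By maximality, each pair in $Z_i\setminus Z_{i-1}$ lies in some $H_l^{(\delta_{i-1})}$ that is not heavy. Hence
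\[
\sum_{i\ge1}\mu\times\mu(Z_i\setminus Z_{i-1})\le\sum_{i\ge1}\frac2{t_i}t_{i-1}^2=2\sum_{i\ge0}t_i^{1/2}<\frac12 .
\]
Let $K$ consist of the pairs outside $\bigcup_iZ_i$ with $|x-y|\ge\delta_0$. It has measure at least $\frac12-t_0$. If $\delta_{i+1}<\delta\le\delta_i$ and $H^{(\delta)}$ contains a pair from $K$, then $\mu(H^{(\delta)})\le t_i=\delta_{i+1}^\eta\le\delta^\eta$, where $\eta$ is defined by $t_0=\delta_1^\eta$.
\end{proof}

\subsection{Typical planes are thin}

Fix $\mu$ and $K$ as in Lemma \ref{lem:plates}, and fix $\beta$. In order to iterate radial projections, we regard $\R^d$ as an affine chart of real projective space $\PP^d$ with the angle metric. On bounded sets this metric is comparable to the Euclidean one. For $x\in\PP^D$, orthogonal projection onto $x^\perp$ induces the radial projection $\pi_x:\PP^D\setminus\{x\}\to\PP(x^\perp)\cong\PP^{D-1}$. For a projective subspace $V\ni x$ of positive dimension,
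\begin{equation}\label{eq:sine}
\dist(z,V)\sim\dist(z,x)\,\dist(\pi_xz,\pi_xV).
\end{equation}
Indeed, this is an identity when each distance is replaced by its sine.

We define measures $\mu_j$ on $\PP^{d-j}$ for $0\le j\le k+1$. Start with $\mu_0=\mu$. Draw a center $x$ from $\mu_j$, and let $\mu_{j+1}$ be the image under $\pi_x$ of $\mu_j$ restricted to $\{y:(x,y)\text{ is allowed}\}$. For $j=0$ the \emph{allowed} pairs are those in $K_R$. For $j\ge1$ they are all pairs of distinct points. In both cases the relation is symmetric.

Thus $\mu_j$ has mass at most $1$, and depends on $R$ and on $j$ centers. Whenever we call a quantity involving $\mu_j$ negligible, we first integrate it over these centers, each against the unnormalized measure from which it was drawn.

For $0\le j\le k$ and $\eps>0$ there is $c>0$ such that, for all centers and all $z$,
\begin{equation}\label{eq:nondeg}
\mu_j(B(z,R^{-\eps}))\lesssim R^{-c}.
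\end{equation}
This is clear for $j=0$. For $j\ge1$, let $x$ be the first center and $\delta=R^{-\min(\eps,\beta)}$. By \eqref{eq:sine}, the points of $K_R|_x$ that project into the ball lie within $O(\delta)$ of a $k$-plane $H\ni x$. If there are any, then $H^{(C\delta)}$ contains a pair from $K$, and Lemma \ref{lem:plates} applies.

\begin{definition}\label{def:m}
Let $m_j$ be the supremum of the $s\ge0$ with the following property. For every $\eps>0$ there is a measure $\nu\le\mu_j$, depending measurably on the centers, such that $|\mu_j-\nu|$ is negligible and
\[
\nu(B(z,\delta))\lesssim R^\eps\delta^s\qquad\text{for all $z$ and all $\delta\ge R^{-1}$}.
\]
\end{definition}

Because of the factor $R^\eps$, the property holds for every finite $s\in[0,m_j]$. We may take $\nu$ to be a restriction of $\mu_j$, by passing to the set where $d\nu/d\mu_j\ge\frac12$. Informally, $m_j$ measures how thin the $j$-plane through $j+1$ typical points is. A related notion is studied in \cite{BOZ}.

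\begin{prop}\label{prop:planes}
$m_2\ge\kappa$.
\end{prop}

We need two lemmas. The first is a version of Orponen's radial projection estimate \cite{Orp}, combined with a generic orthogonal projection as in \cite{DIOWZ}.

\begin{lemma}\label{lem:integer}
Let $0\le j\le k$ and let $0\le n<d-j$ be an integer. If $m_j>n$, then $m_{j+1}\ge n$.
\end{lemma}

The second is the count of pairs described in the introduction. It is an analogue of the submodularity of entropy. In the plane, with $h=0$, it is the familiar fact that one of two transverse projections keeps half of the dimension; compare \cite{Orp}.

\begin{lemma}\label{lem:twotubes}
Let $0\le j\le k-1$, $0\le h\le m_{j+2}$, $\eps>0$ and $R^{-1}\le\delta\le1$. Let $\nu_i$ be measures with $\sum_i\nu_i\le\mu_j$, and let $A_1,A_2>0$ satisfy, for all $i$ and $x$,
\[
\nu_i(B(x,\delta))\le A_1,\qquad\int\min\Big\{1,\frac\delta{\dist(x,z)}\Big\}^h\,d\nu_i(z)\le A_2 .
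\]
Let $\mathrm{Bad}_i$ be the set of allowed pairs $(x,y)$ with
\[
(\pi_y\nu_i)(B(\pi_yx,\delta))>R^\eps\sqrt{A_1A_2}.
\]
Then $\sum_i\nu_i\times\mu_j(\mathrm{Bad}_i)$ is negligible, uniformly in $\delta$, $A_1$, $A_2$ and the $\nu_i$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:planes}, given Lemmas \ref{lem:integer} and \ref{lem:twotubes}]
First, for $0\le j\le k-1$ and $s\ge h\ge0$,
\begin{equation}\label{eq:concave}
m_j\ge s\ \text{ and }\ m_{j+2}\ge h\quad\Longrightarrow\quad m_{j+1}\ge\tfrac12(s+h).
\end{equation}
To see this, apply Lemma \ref{lem:twotubes} to the single measure $\nu$ from Definition \ref{def:m}, at each dyadic $\delta$, with $A_1\sim R^\eps\delta^s$ and $A_2\sim R^\eps\delta^h\log R$. For each center $y$, restrict $\nu$ to those $x$ for which $(x,y)$ is allowed and is bad at no scale, and project by $\pi_y$. The lost mass is negligible, and the image gives mass $\lesssim R^{3\eps}\delta^{(s+h)/2}$ to every $\delta$-ball.

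Since $m_0\ge\alpha>k-1$, repeated use of Lemma \ref{lem:integer} gives
\begin{equation}\label{eq:crude}
m_j\ge k-j\qquad(1\le j\le k).
\end{equation}
We improve this by downward induction, starting from $m_{k+1}\ge0$. Let $2\le j\le k$, put $n=k-j$, and suppose that $m_{j+1}\ge n$. Since $m_{j-1}\ge n+1$, \eqref{eq:concave} gives
\begin{equation}\label{eq:half}
m_j\ge n+\tfrac12 .
\end{equation}
If in addition $m_{j-2}>n+\frac32$, then \eqref{eq:concave} and \eqref{eq:half} give $m_{j-1}>n+1$, and Lemma \ref{lem:integer} gives $m_j\ge n+1$.

For $j\ge3$ the additional condition holds by \eqref{eq:crude}, so the induction reaches $j=2$. If $d$ is even, \eqref{eq:half} then reads $m_2\ge k-\frac32=\kappa$. If $d$ is odd, then $m_0>\frac d2=k-\frac12$, which is the additional condition for $j=2$. Hence $m_2\ge k-1=\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:integer}]
We may assume $n\ge1$. Let $D=d-j$, $n<s<m_j$ and $\theta=\frac{s-n}{2n}$. Given $\eps>0$, put $A=R^{\eps\theta/2}$, and take $\nu$ from Definition \ref{def:m} with $\nu(B(z,\delta))\lesssim A\delta^s$. Cut $\nu$ into $O(1)$ pieces, any two of which lie in a bounded part of one affine chart. Treating two pieces at a time, we may assume that $\nu$ lives in the unit ball of $\R^D$. We claim that
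\begin{equation}\label{eq:moment}
\iint\big(\delta^{-n}\nu(\ell_{xz}^{(\delta)})\big)^\theta\,d\nu(x)\,d\nu(z)\lesssim A\qquad(R^{-1}\le\delta\le1),
\end{equation}
where the diagonal is omitted. Given \eqref{eq:moment}, the pairs with $\nu(\ell_{xz}^{(\delta)})>R^\eps\delta^n$ for some dyadic $\delta$ are negligible. For each center $x$, project the remaining points $z$. By \eqref{eq:sine}, the image gives mass $\lesssim R^\eps\delta^n$ to every $\delta$-ball, as required.

To prove \eqref{eq:moment}, let $\Gamma:\R^D\to\R^n$ be a uniformly random rotation followed by a coordinate projection. Let $g_N$ be the Littlewood--Paley piece of $\Gamma\nu$ at frequency $N\lesssim R$. Polar coordinates and \eqref{eq:energy} give
\[
\EE\|g_N\|_2^2\lesssim N^{n-D}\int_{|\xi|\sim N}|\widehat\nu|^2\lesssim AN^{n-s}.
\]
Since $\|g_N\|_\infty\lesssim N^n$, we get $\EE\|g_N\|_{2+\theta}^{2+\theta}\lesssim AN^{-(s-n)/2}$. The frequencies below $1$ contribute $O(1)$. Take a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on a large ball and $\widehat\varphi$ compactly supported, and let $\varphi_\delta=\delta^{-n}\varphi(\cdot/\delta)$. Summing over dyadic $N$,
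\[
\EE\|\Gamma\nu*\varphi_\delta\|_{2+\theta}^{2+\theta}\lesssim A .
\]
For fixed $x\ne z$, we have $|\Gamma(x-z)|\le\delta|x-z|$ with probability $\gtrsim\delta^n$. In that event $\Gamma$ maps $\ell_{xz}^{(\delta)}\cap B(0,1)$, and in particular $z$, into $B(\Gamma x,C\delta)$. Therefore
\begin{align*}
\iint\nu(\ell_{xz}^{(\delta)})^\theta\,d\nu\,d\nu
&\lesssim\delta^{-n}\,\EE\int\Gamma\nu(B(u,C\delta))^{1+\theta}\,d\Gamma\nu(u)\\
&\lesssim\delta^{n\theta}\,\EE\|\Gamma\nu*\varphi_\delta\|_{2+\theta}^{2+\theta}\lesssim A\delta^{n\theta}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:twotubes}]
By Cauchy--Schwarz, it suffices to show that the triples $(x,y_1,y_2)$ with $(x,y_1),(x,y_2)\in\mathrm{Bad}_i$ have negligible $\nu_i\times\mu_j\times\mu_j$-measure after summing in $i$. Define $L$ by $L^{2+3h+d}=R^\eps$. We discard three negligible sets of triples.

First, by \eqref{eq:nondeg} for $\mu_j$ and $\mu_{j+1}$, we may assume that
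\begin{equation}\label{eq:transverse}
\dist(x,y_1),\quad\dist(x,y_2),\quad\dist(\pi_xy_1,\pi_xy_2)\ \ge\ L^{-1}.
\end{equation}
Let $\Pi$ be the $2$-plane spanned by $x,y_1,y_2$.

Second, let $\pi=\pi_{\pi_xy_1}\circ\pi_x$. When $x$ and $y_1$ are fixed, $\pi y_2$ is distributed according to $\mu_{j+2}$. Since $m_{j+2}\ge h$, we may assume that $\pi y_2$ lies in a set on which $\mu_{j+2}$ gives mass $\lesssim L\rho^h$ to each ball of radius $\rho\ge R^{-1}$. We assume the same with $y_1$ and $y_2$ exchanged.

Now fix $x$ and $z\ne x$, and consider the remaining $(y_1,y_2)$ with $z\in\Pi^{(L^2\delta)}$. By \eqref{eq:transverse} and symmetry, we may suppose that $\dist(\pi_xz,\pi_xy_1)\ge\frac1{2L}$. Two applications of \eqref{eq:sine} give
\[
\dist(z,\Pi)\sim\dist(z,x)\,\dist(\pi_xz,\pi_xy_1)\,\dist(\pi z,\pi y_2).
\]
So, given $y_1$, the point $\pi y_2$ lies in a ball of radius $CL^3\delta/\dist(x,z)$. These pairs $(y_1,y_2)$ therefore have measure $\lesssim L^{1+3h}\min\{1,\delta/\dist(x,z)\}^h$. Integrate in $d\nu_i(z)$ and use Markov's inequality. After discarding a third set, of total measure $\lesssim L^{-1}$, we have
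\begin{equation}\label{eq:lightplane}
\nu_i(\Pi^{(L^2\delta)})\le L^{2+3h}A_2 .
\end{equation}

Fix $i,y_1,y_2$, and let $S$ be the set of remaining $x$. Let $\mathcal T$ be the set of triples $(x,z_1,z_2)$ with $x\in S$ and $\dist(\pi_{y_l}z_l,\pi_{y_l}x)\le\delta$ for $l=1,2$. By the definition of $\mathrm{Bad}_i$,
\[
\nu_i^3(\mathcal T)\ge R^{2\eps}A_1A_2\,\nu_i(S).
\]
For an upper bound, compare two triples $(x,z_1,z_2)$ and $(x',z_1,z_2')$ in $\mathcal T$ with the same $z_1$. By \eqref{eq:sine} at $y_1$, the point $x'$ is within $O(\delta)$ of $\ell_{xy_1}\subset\Pi$. By \eqref{eq:sine} at $y_2$ and \eqref{eq:transverse},
\[
\dist(z_2',\Pi)\lesssim\delta+\dist(\pi_{y_2}x',\pi_{y_2}\Pi)\lesssim L\delta .
\]
If also $z_2'=z_2$, then $x'$ is within $O(\delta)$ of both $\ell_{xy_1}$ and $\ell_{xy_2}$, so $\dist(x,x')\lesssim L\delta$ by \eqref{eq:transverse}. Thus $z_1$ confines $z_2$ to one slab satisfying \eqref{eq:lightplane}, and $(z_1,z_2)$ confines $x$ to one ball of radius $O(L\delta)$. Hence
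\[
\nu_i^3(\mathcal T)\lesssim|\nu_i|\cdot L^{2+3h}A_2\cdot L^dA_1 .
\]
It follows that $\nu_i(S)\lesssim R^{-\eps}|\nu_i|$. Sum in $i$ and integrate in $y_1,y_2$.
\end{proof}

\section{Construction of good cutoffs and Proposition \ref{prop:L2}}\label{sec:cutoff}

\subsection{Profiles}

A \emph{profile} is a nondecreasing $d$-Lipschitz function $f$ on $[0,1]$ with $f(0)=0$ and $f(t)\ge\alpha t$. Define $f_x(t)$ by $\mu(Q_t(x))=R^{-f_x(t)}$, and let
\[
X(f,\eps):=\{x\in E:\|f_x-f\|_\infty\le\eps\}.
\]

Fix a profile $f$. Say that $\tau$ is \emph{attainable at $a\in[0,1]$} if, for some $\eps>0$, there is a cutoff $\chi$ of level $a$ on $X(f,\eps)$ such that
\[
\|U_\chi g\|_2^2\lesssim R^{-\tau}\|g\|_{L^2(\mu)}^2\quad\text{whenever $g$ is supported in one cube of $\cD_a$.}
\]
By restriction, the same then holds for all smaller $\eps$. Let $\Psi(a)\le\infty$ be the supremum of the exponents attainable at $a$, and put
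\[
F(t):=f(t)+\kappa(1-t).
\]

\begin{lemma}\label{lem:steps}
The function $\Psi$ satisfies:
\begin{enumerate}[(a)]
\item $\Psi(a)\ge f(a)$;
\item $\Psi(a)\ge\min\{\Psi(b),\,f(a)+\kappa(1-b)\}$ if $a<b\le1$;
\item $\Psi(a)\ge\Psi(b)-(b-a)$ if $a<b\le\frac{1+a}2$;
\item $\Psi(a)\ge\Psi(b)-\frac12\big(F(b)-\min_{[a,b]}F\big)$ if $0<a<b\le\frac{1+a}2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:onevar}
Properties \textup{(a)--(d)} imply that $\Psi(0)\ge\tau_p$ for every $p\ge d+1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:L2}, given Lemmas \ref{lem:steps} and \ref{lem:onevar}]
For each profile $f$, the exponent $\tau$ is attainable at $0$, on some set $X(f,\eps_f)$. By the Arzel\`a--Ascoli theorem there are finitely many profiles $f_1,\dots,f_n$ such that every profile is within $\eps_{f_i}/2$ of some $f_i$. Let $\eps=\min_i\eps_{f_i}/2$.

A cube of $\cD_s$ contains $\lesssim R^{d(t-s)}$ cubes of $\cD_t$. So, for $x$ outside a set of measure $\lesssim R^{-\eps}(\log R)^2$, we have $f_x(t)\le f_x(s)+d(t-s)+\eps$ for all $s\le t$. Also $f_x(t)\ge\alpha t-\eps$ for large $R$. For such $x$, the function
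\[
t\mapsto\max\Big\{\alpha t,\ \inf_{s\le t}\big(f_x(s)+d(t-s)\big)\Big\}
\]
is a profile within $\eps$ of $f_x$. Thus the sets $X(f_i,\eps_{f_i})$ cover $E$ up to a negligible set. Make them disjoint, use the corresponding cutoff on each, and put $\chi=0$ on the rest. Since $E$ lies in one cube of $\cD_0$, the triangle inequality gives $\|U_\chi\|^2\lesssim R^{-\tau}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:steps}}

We use nonstationary phase in the following form. Suppose that $\Lambda\gtrsim1$, $r|z|\lesssim\Lambda^2$ and $|\nabla^m\zeta|\lesssim_m\Lambda^m$ for all $m$. Then
\begin{equation}\label{eq:nsp}
r|z\wedge\omega|\gtrsim R^\eps\Lambda\ \text{ on }\operatorname{supp}\zeta\quad\Longrightarrow\quad\int_{S^{d-1}}e^{irz\cdot\omega}\zeta(\omega)\,d\omega=\RapDec(R).
\end{equation}
Indeed, the gradient of the phase has size $r|z\wedge\omega|$ and all its derivatives are $O(\Lambda^2)$, so each integration by parts gains $R^{-\eps}$.

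Part (a) follows from Cauchy--Schwarz with $\chi\equiv1$, since a cube $Q\in\cD_a$ meeting $X(f,\eps)$ has $\mu(Q)\le R^{\eps-f(a)}$.

For the other parts, let $\tau$ be attainable at $b$, with a cutoff $\chi$ on $X=X(f,\eps)$. We may take $\eps$ as small as we like. Let $g$ be supported in $Q\cap X$, where $Q\in\cD_a$, with $\|g\|_{L^2(\mu)}=1$. Let $q,q'$ run over the cubes of $\cD_b$ that meet $Q\cap X$, and put $u_q=U_\chi(g1_q)$. Then
\begin{equation}\label{eq:children}
\sum_q\|u_q\|_2^2\lesssim R^{-\tau}.
\end{equation}

\smallskip
\emph{Part (b).} We keep $\chi$, which is also a cutoff of level $a$, and expand $\|\sum_qu_q\|_2^2$. Equal or adjacent cubes contribute $\lesssim R^{-\tau}$ by \eqref{eq:children}. If $x$ and $x'$ lie in nonadjacent cubes, then $\Lambda:=(r|x-x'|)^{1/2}\gtrsim R^{(1-b)/2}$. By \eqref{eq:nsp}, only two caps of radius $R^\eps/\Lambda$ contribute to the kernel, so
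\[
\Big|\int e^{-ir(x-x')\cdot\omega}\chi(x,\omega)\chi(x',\omega)\,d\omega\Big|\lesssim R^{d\eps-\kappa(1-b)}.
\]
Since $\|g\|_{L^1(\mu)}^2\le\mu(Q)\le R^{\eps-f(a)}$, part (b) follows on letting $\eps\to0$.

\smallskip
\emph{Parts (c) and (d).} Put $w=R^{\eps-b}$ and $\Lambda=R^{(1-a)/2}$. The hypothesis $b\le\frac{1+a}2$ says that
\begin{equation}\label{eq:admissible}
R^{b-a}\le\Lambda\le R^{1-b}.
\end{equation}
Let $c_q$ be the center of $q$. For a number $M$ to be chosen, define
\[
N_q(\omega,s):=\#\{q':|(c_q-c_{q'})\wedge\omega|\le s\},\qquad G_q:=\{\omega:N_q(\omega,3w)\le M\}.
\]
Choose a smooth $\chi_q:S^{d-1}\to[0,1]$ that equals $1$ on the $cwR^a$-neighborhood of $G_q$, is supported in the $2cwR^a$-neighborhood, and has $|\nabla^m\chi_q|\lesssim_mR^{m(b-a)}$. Since $|c_q-c_{q'}|\lesssim R^{-a}$, we have $N_q(\omega,2w)\le M$ on the support of $\chi_q$ if the constant $c$ is small. Do this in every $Q$, and set
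\[
\widetilde\chi(x,\omega):=\chi_q(\omega)\chi(x,\omega)\qquad(x\in q\cap X).
\]
By \eqref{eq:admissible}, $\widetilde\chi$ satisfies Definition \ref{def:cutoff}(i) at level $a$.

Expand $\|U_{\widetilde\chi}g\|_2^2=\|\sum_q\chi_qu_q\|_2^2$. If $|(c_q-c_{q'})\wedge\omega|\ge w$, then $r|(x-x')\wedge\omega|\gtrsim R^\eps\Lambda$ for all $x\in q$ and $x'\in q'$, by \eqref{eq:admissible}. So \eqref{eq:nsp} lets us insert in the $(q,q')$ term a smooth cutoff to $|(c_q-c_{q'})\wedge\omega|\le2w$, whose $m$th derivatives are $O(R^{m(b-a)})$. Up to $\RapDec(R)$,
\begin{align*}
\|U_{\widetilde\chi}g\|_2^2&\le\sum_{q,q'}\int_{|(c_q-c_{q'})\wedge\omega|\le2w}|\chi_qu_q|\,|\chi_{q'}u_{q'}|\,d\omega\\
&\le\sum_q\int N_q(\omega,2w)\,|\chi_qu_q|^2\,d\omega\lesssim MR^{-\tau}.
\end{align*}
It remains to choose $M$ so that $\widetilde\chi$ satisfies Definition \ref{def:cutoff}(ii).

For (c), take $M=R^{b-a+d\eps}$. Then $G_q$ is the whole sphere, and $\widetilde\chi=\chi$.

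For (d), write $\sigma=\frac12(F(b)-\min_{[a,b]}F)$ and take $M=R^{\sigma+C_0\eps}$, with $C_0=C_0(d)$ large. We have $G_q=-G_q$ and $wR^a\ge R^{\eps-1/2}$. So it suffices to show that the pairs
\begin{equation}\label{eq:badpairs}
(x,y)\in K_R,\qquad x\in X,\qquad\frac{x-y}{|x-y|}\notin G_{Q_b(x)}
\end{equation}
form a negligible set.

For $Q\in\cD_a$, let $\nu_Q$ be the restriction of $\mu$ to the union of the cubes $q$ that meet $Q\cap X$. Then $|\nu_Q|\le R^{\eps-f(a)}$, and $\nu_Q(B(z,R^{-t}))\lesssim R^{\eps-f(t)}$ for $a\le t\le b$. By Proposition \ref{prop:planes}, we may apply Lemma \ref{lem:twotubes} to the measures $\nu_Q$ with $j=0$, $h=\kappa$ and $\delta=Cw$. Summing over dyadic annuli shows that we can take
\[
A_1=R^{O(\eps)-f(b)},\qquad A_2=R^{O(\eps)}\max_{a\le t\le b}R^{-f(t)-\kappa(b-t)}=R^{O(\eps)+2\sigma-f(b)}.
\]
Suppose that $(x,y)$ satisfies \eqref{eq:badpairs} and $x\in Q$. Then more than $M$ cubes $q'\subset Q$ lie within $O(w)$ of $\ell_{xy}$. Since $a>0$, they are at distance $\gtrsim1$ from $y$, so $\pi_y$ maps them into $B(\pi_yx,\delta)$ if $C$ is large. Their total mass is at least $MR^{-f(b)-\eps}>R^\eps\sqrt{A_1A_2}$. Thus $(x,y)\in\mathrm{Bad}_Q$, and such pairs are negligible. Letting $\eps\to0$ proves (c) and (d). \qed

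\subsection{Proof of Lemma \ref{lem:onevar}}

Let $\Phi(a):=\min\{f(1),\inf_{t\ge a}\Psi(t)\}$. Then $\Phi$ is nondecreasing, $\Phi\le\Psi$, and $f\le\Phi\le f(1)$. It inherits (b)--(d), because replacing $a$ by $t\in[a,b)$ preserves their hypotheses and does not decrease their right-hand sides. By (c), $\Phi$ is $1$-Lipschitz on $[0,1)$, and it is continuous at $1$ since $f\le\Phi\le f(1)$. By continuity, (d) also holds for $\Phi$ when $a=0$.

Call $a$ \emph{active} if $\Phi(t)>\Phi(a)$ for all $t\in(a,1]$, and let $\cA$ be the closure of the set of active points. We claim that every $a\in\cA$ satisfies
\begin{gather}
\Phi(a)\ge F(a),\label{eq:active1}\\
2\Phi(b)-F(b)\le2\Phi(a)-F(a)\qquad\big(a\le b\le\tfrac{1+a}2\big).\label{eq:active2}
\end{gather}
Both are clear for $a=1$. By continuity we may assume that $a<1$ is active. Then \eqref{eq:active1} follows from (b) on letting $b\downarrow a$. If the minimum of $F$ on $[a,b]$ were attained at some $t>a$, then (d) on $[a,t]$ would give $\Phi(a)\ge\Phi(t)$, which is false. So the minimum is $F(a)$, and (d) becomes \eqref{eq:active2}.

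Let $u$ be the largest point at which $\Phi-f/p$ attains its minimum on $[0,1]$. It is active, since $f$ is nondecreasing. Let $v$ be the largest point of $\cA\cap[u,1]$ with
\[
2\Phi(v)-F(v)\le2\Phi(u)-F(u).
\]
Put $b=\frac{1+v}2$ and $\gamma=\Phi(v)-\Phi(u)$. By \eqref{eq:active2}, the last inequality persists when $v$ is replaced by any point of $[v,b]$. So $(v,b]$ contains no active point. This forces $\Phi(b)=\Phi(v)$, since the last point at which $\Phi$ takes a value strictly between them would be active. Consequently
\[
F(v)\ge F(u)+2\gamma,\qquad F(b)\ge F(u)+2\gamma .
\]
Since $\gamma\le v-u$, we have $b-u\ge\frac12(1-u+\gamma)$. By the choice of $u$,
\[
p\gamma\ge f(b)-f(u)=F(b)-F(u)+\kappa(b-u)\ge2\gamma+\frac\kappa2(1-u+\gamma).
\]
Hence $\gamma\ge\frac{\kappa}{2p-4-\kappa}(1-u)$. Also $\Phi(u)=\Phi(v)-\gamma\ge F(u)+\gamma$, by \eqref{eq:active1} at $v$. Therefore
\begin{align*}
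\Psi(0)\ge\Phi(0)\ge\Phi(u)-\frac{f(u)}p
&\ge\Big(1-\frac1p\Big)f(u)+\kappa(1-u)+\gamma\\
&\ge\Big(1-\frac1p\Big)\alpha u+\Big(\kappa+\frac\kappa{2p-4-\kappa}\Big)(1-u).
\end{align*}
The right-hand side is at least $\tau_p$. \qed

\section{Distance measures and Proposition \ref{prop:distance}}\label{sec:distance}

For $x\in E$, let $\lambda_R^x$ be the image of $|x-y|^{-\kappa}1_{K_R}(x,y)\,d\mu(y)$ under $y\mapsto|x-y|$. Fix an even, real, smooth function $\vartheta$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $S_R$ be the Fourier multiplier on $\R$ with symbol $\vartheta(r/R)$.

\begin{lemma}\label{lem:band}
Under the hypotheses of Proposition \ref{prop:distance}, the quantity
\[
\int\|(S_{2R}-S_R)\lambda_R^x\|_{L^1(0,2)}\,d\mu(x)
\]
is negligible.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:distance}, given Lemma \ref{lem:band}]
As $R\to\infty$, the measures $\lambda_R^x$ decrease to a measure $\lambda^x$ carried by $\Delta_x(E)\cap(0,1]$. It is nonzero for a set of $x$ of positive measure, since $\mu\times\mu(K)>0$. We sum by parts, as in a remark in \cite[Section 4]{DORZ}:
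\[
S_{2R}\lambda_{2R}^x-S_R\lambda_R^x=(S_{2R}-S_R)\lambda_R^x-S_{2R}(\lambda_R^x-\lambda_{2R}^x).
\]
For $\mu$-almost every $x$, the first terms are summable in $L^1(0,2)$ over dyadic $R$, by Lemma \ref{lem:band}. The second terms have norm $\lesssim|\lambda_R^x|-|\lambda_{2R}^x|$, which telescopes. So $S_R\lambda_R^x$ converges in $L^1(0,2)$. Its weak limit is $\lambda^x$, which is therefore absolutely continuous. For any such $x$ with $\lambda^x\ne0$, we get $|\Delta_x(E)|>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:band}]
Let $\psi(r)=\vartheta(r/2)-\vartheta(r)$, which is supported in $1\le|r|\le4$. Then
\[
(S_{2R}-S_R)\lambda_R^x(t)=\frac1\pi\operatorname{Re}\int_{K_R|_x}|x-y|^{-\kappa}\int_0^\infty e^{ir(|x-y|-t)}\psi(r/R)\,dr\,d\mu(y).
\]
For a function $\zeta$ on the sphere, define
\[
\cK_\zeta(z,t):=\int_0^\infty\int_{S^{d-1}}e^{ir(z\cdot\omega-t)}\zeta(\omega)\,d\omega\;r^\kappa\psi(r/R)\,dr .
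\]
For $|z|\sim1$, \eqref{eq:sphere} shows that
\[
\cK_1(z,t)=c_d|z|^{-\kappa}\int_0^\infty e^{ir(|z|-t)}\psi(r/R)\,dr
\]
up to an error of norm $O(R^{-1/2})$ in $L^1(0,2)$. Indeed, the term with phase $-r(|z|+t)$ is $\RapDec(R)$, and Plancherel's theorem bounds the remainder. So it suffices to show that
\begin{equation}\label{eq:target}
\int\Big\|\int_{K_R|_x}\cK_\zeta(x-y,\cdot)\,d\mu(y)\Big\|_{L^1(0,2)}\,d\mu(x)
\end{equation}
is negligible for $\zeta=1-\chi(x,\cdot)$ and for $\zeta=\chi(x,\cdot)$.

\smallskip
\emph{The bad part: $\zeta=1-\chi(x,\cdot)$.} Let the exceptional set in Definition \ref{def:cutoff}(ii) have measure $\lesssim R^{-c}$. We may decrease $\eps$ there without changing this set, so assume $d\eps<c$. By \eqref{eq:nsp} with $\Lambda=R^{1/2}$, we may cut $\zeta$ off smoothly to $|(x-y)\wedge\omega|\le R^{\eps-1/2}$, at a cost of $\RapDec(R)$. For nonexceptional pairs nothing is left. For exceptional pairs, $\omega$ ranges over a set of measure $\lesssim R^{d\eps-\kappa}$, and for each $\omega$ the integral in $r$ has norm $\lesssim R^\kappa$ in $L^1(dt)$. So \eqref{eq:target} is $\lesssim R^{d\eps-c}$.

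\smallskip
\emph{The good part: $\zeta=\chi(x,\cdot)$.} Each slice $K_R|_x$ is a union of some of the $O(R^{d\beta})$ cubes $P\in\cD_\beta$ that meet $E$. For one such cube, put $v_r(\omega)=\int_Pe^{-iry\cdot\omega}\,d\mu(y)$. Then
\[
\int_P\cK_\zeta(x-y,t)\,d\mu(y)=\int_0^\infty e^{-irt}\,(U_\chi^*v_r)(x)\,r^\kappa\psi(r/R)\,dr .
\]
By Plancherel's theorem in $t$, the hypothesis on $U_\chi$, and \eqref{eq:energy}, the squared norm of this function in $L^2(d\mu(x)\,dt)$ is
\[
\lesssim R^{-\tau}\int_R^{4R}\|v_r\|_2^2\,r^{d-1}\,dr\lesssim R^{d-\alpha-\tau}.
\]
By Cauchy--Schwarz and summation over $P$, \eqref{eq:target} is $\lesssim R^{d\beta+(d-\alpha-\tau)/2}$. The exponent is negative by hypothesis.
\end{proof}

This completes the proof of Theorem \ref{thm:pinned}, and hence of Theorem \ref{thm:main}.

\section{Proof of Theorem \ref{thm:better}}\label{sec:better}

The argument in Section \ref{sec:main} uses only that $\alpha>\frac d2$ and that $\tau_p>d-\alpha$ for some $p\ge d+1$. The number $e=e_d$ is the smaller root of
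\begin{equation}\label{eq:quadratic}
2(d+5)e^2-(5d+3)e+d=0 .
\end{equation}
Since $17d^2-10d+9=(3d+1)^2+8(d-1)^2$, we have $e<\frac d{4d+2}=\frac14-\frac1{8d+4}$. Put $\alpha_0=\frac d2+e$ and $p=\frac{\alpha_0}{2e}$, so that $p>d+1$. Then $(1-\frac1p)\alpha_0=d-\alpha_0$, and \eqref{eq:quadratic} gives
\[
\kappa+\frac\kappa{2p-4-\kappa}=\kappa+\frac{(d-1)e}{d-(d+5)e}=\kappa+\frac12-e=d-\alpha_0 .
\]
By \eqref{eq:taup}, $\tau_p\ge d-\alpha_0>d-\alpha$ for every $\alpha>\alpha_0$. \qed

\end{document}
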